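\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\crad}{cr}
\DeclareMathOperator{\len}{length}

\title{The Loewner transform gains exactly half a derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wong and Lind--Tran showed that a Loewner slit is half a derivative smoother than its driving function. We turn this into an equivalence. For every $s>1/2$, the driver is in the H\"older--Zygmund class $\mathcal C^s$ if and only if the slit is a regular $\mathcal C^{s+1/2}$ arc. There are no exceptional exponents, and the same holds in Besov spaces. This proves a conjecture stated by Rohde and Wang. We also treat the endpoint $s=1/2$. A slit is asymptotically smooth if and only if its driver has half a derivative in VMO. A quasiarc has big pieces of chord-arc curves if and only if its driver has half a derivative in BMO. Both results come from a formula for the length of a quasiarc.
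\end{abstract}

\section{Introduction}

A \emph{slit} is a simple curve $\gamma:[0,T]\to\HH\cup\{0\}$ with $\gamma(0)=0$, parametrized so that the conformal map $g_t:\HH\setminus\gamma[0,t]\to\HH$ satisfies $g_t(z)=z+2t/z+O(z^{-2})$. Its \emph{driver} is $\lambda(t)=g_t(\gamma(t))$, and $\partial_tg_t=2/(g_t-\lambda(t))$. Following \cite{RW}, we make the base an ordinary point of the curve by setting
\[
\eta(t)=-\tfrac14\gamma(t)^2\quad(0\le t\le T),\qquad \eta(t)=t,\quad\lambda(t)=0\quad(t\le0).
\]
Then $\eta:(-\infty,T]\to\C$ is a simple curve. On $(0,T]$, the curves $\gamma$ and $\eta$ have the same local regularity.

Write $\mathcal C^s=B^s_{\infty,\infty}$. For $s\notin\mathbb N$ this is the H\"older class $C^s$. For $s=n+1$ it consists of the $C^n$ functions whose $n$th derivative is in the Zygmund class, and it strictly contains $C^{n,1}$. A parametrization is \emph{regular} if it is $C^1$ with nonvanishing derivative.

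\subsection*{Previous results}

\emph{From driver to curve.} Wong \cite{Wo} proved that $\lambda\in C^s$ implies $\gamma\in C^{s+1/2}$ for $1/2<s\le2$, with a logarithmic loss at $s=3/2$. Mesikepp \cite{Me} showed that this loss occurs. Lind and Tran \cite{LT} extended Wong's theorem to all $s>2$. When $s+1/2$ is an integer they obtain a Zygmund class, and they leave its optimality open.

\emph{From curve to driver.} Earle and Epstein \cite{EE} proved that $C^n$ curves have $C^{n-1}$ drivers for $n\ge2$. Rohde and Wang \cite{RW} state the conjecture that $C^{s+1/2}$ curves have $C^s$ drivers for all $s>1/2$. They prove it for $s\le3/2$, with logarithmic losses at $s=1$ and $s=3/2$.

\emph{At the critical scaling.} Drivers with $\frac12$-H\"older seminorm less than $4$ generate quasiarcs \cite{MR,Li}. Sufficient conditions for rectifiability are a Dini-type condition \cite{RTZ}, the condition $\lambda'\in L^2$ \cite{FS}, and a condition on the variation of $\lambda$ \cite{STW}. By theorems of Wang \cite{Wa} and Bishop \cite{Bi}, finite Loewner energy corresponds exactly to chord-arc curves of class $H^{3/2}$.

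\subsection*{New results}

Let $J=(t_-,t_+]$ be an interval. We write $f\in B^s_{p,q,\loc}(J)$ if every point of $J$, including $t_+$, has a relative neighbourhood on which $f$ agrees with an element of the Besov space $B^s_{p,q}(\R)$.

\begin{thm}\label{T1}
Let $1<p\le\infty$, $1\le q\le\infty$ and $s>\frac12+\frac1p$. For any slit and any bounded interval $J=(t_-,t_+]\subset(-\infty,T]$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\lambda\in B^s_{p,q,\loc}(J)$.
\item[(ii)] $\eta\in B^{s+1/2}_{p,q,\loc}(J)$ and $\eta'\ne0$ on $J$.
\item[(iii)] The arc $\eta(J)$ has some regular parametrization of class $B^{s+1/2}_{p,q,\loc}$.
\end{enumerate}
In particular, for every $s>1/2$, $\lambda$ is locally $\mathcal C^s$ on $(0,T]$ if and only if $\gamma(0,T]$ is locally a regular $\mathcal C^{s+1/2}$ arc.
\end{thm}

Nothing is assumed outside $J$. Already for $p=q=\infty$, the theorem gives the following.
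\begin{itemize}
\item The conjecture in \cite{RW} holds for every non-integer $s>1/2$. For integer $s$ the exact conclusion is the Zygmund class. The logarithmic loss in \cite{RW} is removable at $s=3/2$, and is not removable at $s=1$.
\item For integer $s$, the hypothesis of Wong and Lind--Tran can be weakened to the Zygmund condition on $(0,T]$, and no further.
\item The Zygmund class in the theorem of Lind and Tran is optimal: every slit of that class has a driver that is locally $C^s$.
\end{itemize}
The case $p=q=2$ says that $H^s$ drivers correspond to $H^{s+1/2}$ curves for all $s>1$. The theorem does not cover the line $s=\frac12+\frac1p$. At $t=0$ it concerns $\eta$, and not the curve $\gamma(t^2)$ studied in \cite{Wo,LT}.

We turn to the endpoint $s=1/2$. For a compact interval $I=[a,b]\subset(-\infty,T]$, put
\[
d(I)=\diam\eta(I),\qquad \operatorname{ch}(I)=|\eta(b)-\eta(a)|.
\]
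The curve $\eta$ is a \emph{$K$-quasiarc} if $d(I)\le K\operatorname{ch}(I)$ for all $I$. It is \emph{asymptotically smooth} if $\len\eta(I)/\operatorname{ch}(I)\to1$ uniformly as $\operatorname{ch}(I)\to0$. An arc is \emph{$M$-chord-arc} if each subarc has length at most $M$ times its chord. We say that $\eta$ has \emph{big pieces of chord-arc curves} if there is $M$ such that for each $I$ some compact $M$-chord-arc arc $\Sigma$ satisfies
\[
\mathcal H^1(\Sigma\cap\eta(I))\ge d(I)/M.
\]
These are the analogues for arcs of the conditions that characterize quasicircles whose Riemann map $f$ has $\log f'$ in VMOA \cite{Po} or in BMOA \cite{BJ}. For the driver, put
\[
S_h(t)=\int_0^h\frac{|\lambda(t)-\lambda(t-u)|^2}{u^2}\,du,\qquad S=S_\infty,\qquad
[\lambda]_I^2=\frac1{|I|}\iint_{I\times I}\frac{|\lambda(x)-\lambda(y)|^2}{|x-y|^2}\,dx\,dy .
\]
The condition $\sup_I[\lambda]_I<\infty$ is Strichartz's characterization \cite{St} of functions with half a derivative in BMO.

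\begin{thm}\label{T2}
Let $\eta$ be a $K$-quasiarc. The function $E$ defined in \eqref{E} satisfies $C^{-1}S\le E\le CS$ pointwise, with $C=C(K)$. For every $I$,
\[
\len\eta(I)=\int_Ie^{E(t)}\,dt\ \in(0,\infty].
\]
\end{thm}

\begin{thm}\label{T3}
\begin{enumerate}
\item[(a)] For any slit, $\eta$ is asymptotically smooth if and only if $[\lambda]_I\to0$ uniformly as $|I|\to0$.
\item[(b)] A quasiarc $\eta$ has big pieces of chord-arc curves if and only if $\sup_I[\lambda]_I<\infty$.
\item[(c)] If $\eta$ is chord-arc, then $\sup_I[\lambda]_I<\infty$. If this supremum is below an absolute constant, then $\eta$ is chord-arc.
\end{enumerate}
\end{thm}

\begin{cor}\label{C4}
If the modulus of continuity $\omega$ of $\lambda$ satisfies $\int_0^1\omega(u)^2u^{-2}du<\infty$, then $\eta$ is bi-Lipschitz and asymptotically smooth. This applies to $\omega(u)=O(\sqrt u\,|\log u|^{-\theta})$ when $\theta>1/2$. For $\theta=1/2$ there is such a driver whose slit has no rectifiable subarc.
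\end{cor}

To my knowledge these results are new, apart from the cases of Theorem~\ref{T1} credited above.

For Theorem~\ref{T1} we rewrite Wong's formula for $\gamma'$ as
\[
\log\eta'=-\tfrac{i\sqrt\pi}2D^{1/2}\lambda+R,
\]
where $R$ is strictly smoother than $D^{1/2}\lambda$. Both directions then follow as in elliptic regularity theory. Theorem~\ref{T2} rests on the evolution equation for the conformal radius, which is standard in SLE theory. The integrand defining $E$ also appears in \cite{FS}, and the form of the result is modelled on the length estimates of \cite{BJ}.

\section{Preliminaries}

Let $\Omega_r=\C\setminus\eta(-\infty,r]$. Define conformal maps $G_r:\Omega_r\to\HH$ by
\[
G_r(z)=2i\sqrt{z-r}\quad(r\le0),\qquad G_r(z)=g_r(2i\sqrt z)-\lambda(r)\quad(r\ge0).
\]
They send $\eta(r)$ to $0$ and $\infty$ to $\infty$, and $\partial_r(G_r+\lambda(r))=2/G_r$. For $u>0$ put
\[
Z(u,t)=X+iY=G_{t-u}(\eta(t)).
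\]
This is the tip of the slit of capacity $2u$ driven by $\lambda(t-u+\cdot)-\lambda(t-u)$. So it depends only on the increments of $\lambda$ in $[t-u,t]$, and it tends to $0$ as $u\to0$. Loewner's equation gives
\begin{equation}\label{Z}
Z(u,t)=\lambda(t)-\lambda(t-u)-\int_0^u\frac{2\,dx}{Z(x,t)}.
\end{equation}
Taking real and imaginary parts,
\begin{equation}\label{XY}
\lambda(t)-\lambda(t-u)=X(u,t)+\int_0^u\frac{2X}{|Z|^2}\,dx,\qquad \partial_uY^2=\frac{4Y^2}{|Z|^2},\qquad Y^2\le4u.
\end{equation}
Let $\|\lambda\|_{1/2,I}$ denote the $\frac12$-H\"older seminorm on $I$. If $\sigma=\|\lambda\|_{1/2,[t-u,t]}\le1$, then $|X|\le\sigma\sqrt u$ and $Y^2\ge(4-\sigma^2)u$ by \cite[Lemma~3.1]{Wo}. Hence
\begin{equation}\label{w}
Z(u,t)=2i\sqrt u\,(1+w(u,t)),\qquad|w(u,t)|\le\sigma.
\end{equation}

Let $\crad(h,t)=2Y(h,t)/|G_{t-h}'(\eta(t))|$ be the conformal radius of $\Omega_{t-h}$ at $\eta(t)$. By Koebe's theorem it lies between $\dist(\eta(t),\partial\Omega_{t-h})$ and four times this distance. Define
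\begin{equation}\label{E}
E_h(t)=\int_h^\infty\frac{4X(u,t)^2}{|Z(u,t)|^4}\,du,\qquad E=E_0.
\end{equation}
Then
\begin{equation}\label{cr}
\partial_h\log\crad(h,t)=\frac{4Y^2}{|Z|^4},\qquad \crad(h,t)=Y(h,t)^2e^{E_h(t)}.
\end{equation}
The first identity follows from \eqref{XY} and $\partial_r\log G_r'=-2/G_r^2$. It gives $\partial_h\log(\crad/Y^2)=-4X^2/|Z|^4$. For large $h$ we have $\crad=Y|Z|$, so $\crad/Y^2\to1$ as $h\to\infty$. This proves the second identity.

\section{Proof of Theorem \ref{T1}}

Replacing $\lambda$ by $\lambda(\cdot-N)$, with $N>0$, replaces $\eta$ by $\eta(\cdot-N)+N$. So we may assume $t_->0$. Fix $p,q$ and write $B^\rho=B^\rho_{p,q}(\R)$. All smoothness indices below are positive.

\subsection{Besov spaces}

We use the following standard facts \cite{BCD,RS,Tr}.
\begin{enumerate}
\item[(B1)] If $\rho>1/p$, the elements of $B^\rho$ lie in $\mathcal C^{\rho-1/p}$. If $\rho'>\rho$, then $\mathcal C^{\rho'}_\loc\subset B^\rho_\loc$. Also $f\in B^{\rho+1}$ if and only if $f,f'\in B^\rho$.
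\item[(B2)] $\|f-f(\cdot-u)\|_{B^{\rho-\theta}}\le Cu^\theta\|f\|_{B^\rho}$ for $0\le\theta\le1$ and all $u>0$.
\item[(B3)] $\|fg\|_{B^\rho}\le C(\|f\|_\infty\|g\|_{B^\rho}+\|g\|_\infty\|f\|_{B^\rho})$. If $\rho_0>1/p$ and $\rho\le\rho_0$, then $B^{\rho_0}\cdot B^\rho\subset B^\rho$. A smooth function of a continuous $B^\rho_\loc$ function is in $B^\rho_\loc$.
\item[(B4)] A Fourier multiplier with a smooth symbol of order $m$ maps $B^\rho$ to $B^{\rho-m}$.
\item[(B5)] The norm of $B^\rho$ satisfies Minkowski's integral inequality, and is lower semicontinuous under distributional convergence.
\end{enumerate}

Fix $0<\delta<1/2$. For compactly supported $f\in C^{1/2+\delta}(\R)$, the half derivative is
\[
D^{1/2}f(t)=\frac1{2\sqrt\pi}\int_0^\infty\frac{f(t)-f(t-u)}{u^{3/2}}\,du.
\]

\begin{lemma}\label{linear}
For such $f$ and $\beta>1/2$, we have $f\in B^\beta_\loc(J)$ if and only if $D^{1/2}f\in B^{\beta-1/2}_\loc(J)$.
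\end{lemma}

\begin{proof}
Let $k(t)=(\pi t)^{-1/2}1_{t>0}$. Then $D^{1/2}f=k'*f$ and $f=k*D^{1/2}f$. Let $\chi$ be a smooth cutoff, equal to $1$ near $0$ and supported in $(-\tau,\tau)$. The kernels $(1-\chi)k$ and $(1-\chi)k'$ are smooth and supported in $[0,\infty)$, so they contribute smooth functions. The Fourier transforms of $\chi k$ and $\chi k'$ are symbols of order $-1/2$ and $1/2$. Convolution with these kernels at $t$ uses only values in $[t-\tau,t]$. Take $\tau$ small and apply (B4).
\end{proof}

\begin{lemma}\label{comp}
Let $\ell$ be an increasing $C^1$ diffeomorphism between intervals. Then $f\mapsto f\circ\ell$ preserves $B^\rho_\loc$ for $\rho<1$. If $\ell'\in B^{\rho_0}_\loc$ with $\rho_0>1/p$, this holds for all $\rho\le\rho_0+1$, and $(\ell^{-1})'\in B^{\rho_0}_\loc$.
\end{lemma}

\begin{proof}
The statement is local. So we may assume that $\ell$ is a diffeomorphism of $\R$ and that $\ell'$ is a constant plus a compactly supported function. Composition is bounded on $L^p$ and $W^{1,p}$, hence on $B^\rho$ for $\rho<1$ by real interpolation. By (B3) and the formula $(f\circ\ell)'=(f'\circ\ell)\ell'$, boundedness on $B^\rho$ with $\rho\le\rho_0$ implies boundedness on $B^{\rho+1}$. Interpolation now gives $\rho=1$, and induction gives the stated range.

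For $m=\ell^{-1}$ we have $m'=(1/\ell')\circ m$. So $m'\in B^{\rho_1}_\loc$ for any $\rho_1\in(1/p,\min(1,\rho_0))$. Applying what we have proved to $m$ improves $\rho_1$ to $\min(\rho_0,\rho_1+1)$. Repeat this step.
\end{proof}

\subsection{The tangent angle is a half derivative}

\begin{prop}\label{main}
Let $\beta>1/2$ and $0<\eps<\delta<1/2$. There is $\sigma\in(0,1/4]$ with the following property. Suppose that $\lambda\in B^\beta\cap C^{1/2+\delta}$ has compact support in $(0,\infty)$ and that $\|\lambda\|_{1/2,\R}\le\sigma$. Then $\eta$ is regular on $(0,\infty)$, and there
\begin{equation}\label{formula}
\eta'=\exp\Big(-\frac{i\sqrt\pi}2D^{1/2}\lambda+R\Big)\qquad\text{with }R\in B^{\beta-1/2+\eps}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: an equation in which $t$ is only a parameter.} Put
\[
a(u,t)=\frac{\lambda(t)-\lambda(t-u)}{2i\sqrt u},\qquad P(w)=\frac{w^2}{1+w},\qquad Q(w)=-\frac{w^2(2+w)}{2(1+w)^2}.
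\]
Define two operators acting in the variable $u$:
\[
\cA f(u)=\frac1{2\sqrt u}\int_0^u\frac{f(x)}{\sqrt x}\,dx,\qquad\cM f(u)=\frac1{2u}\int_0^uf(x)\,dx.
\]
Dividing \eqref{Z} by $2i\sqrt u$ gives $1+w=a+\cA[(1+w)^{-1}]$. Since $\cA1=1$ and $(1+w)^{-1}=1-w+P(w)$, this reads $w+\cA w=a+\cA P(w)$. By Fubini's theorem, $\cM\cA=\cA-\cM$ on bounded functions. Applying $\mathrm{Id}-\cM$ therefore gives
\begin{equation}\label{fix}
w=a-\cM a+\cM P(w).
\end{equation}

\emph{Step 2: the identity.} By \cite[Corollary 4.3 and Theorem 4.7]{Wo}, if $\lambda\in C^{1/2+\delta}$ and $\|\lambda\|_{1/2}\le1$, then $\gamma$ is $C^1$ for $t>0$ and
\[
\gamma'(t)=\frac i{\sqrt t}\exp\int_0^t\Big(\frac1{2u}+\frac2{Z(u,t)^2}\Big)du.
\]
For $u\ge t$ we have $Z^2=-4(\eta(t)+u-t)$. So the same integrand has integral $\frac12\log(\eta(t)/t)$ over $[t,\infty)$. Since $\eta'=-\gamma\gamma'/2$ and $\gamma=2i\sqrt\eta$, we obtain
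\[
\eta'(t)=\exp\int_0^\infty\frac{1-(1+w)^{-2}}2\,\frac{du}u=\exp\int_0^\infty\Big(w-\frac12P(w)+Q(w)\Big)\frac{du}u.
\]
For fixed $t$, both $a$ and $w$ are $O(u^\delta)$ at $0$, by \eqref{w}, and $O(u^{-1/2})$ at $\infty$. Fubini's theorem gives $\int_0^\infty\cM f\,du/u=\frac12\int_0^\infty f\,du/u$. Hence, by \eqref{fix},
\[
\int_0^\infty\Big(w-\frac12P(w)\Big)\frac{du}u=\frac12\int_0^\infty a\,\frac{du}u=-\frac{i\sqrt\pi}2D^{1/2}\lambda(t).
\]
This is the identity in \eqref{formula}, with $R(t)=\int_0^\infty Q(w(u,t))\,du/u$ for $t\in\R$.

\emph{Step 3: the remainder.} Let $\|\cdot\|$ be the norm of $B^{\beta-1/2+\eps}$ in the variable $t$. By (B3), $\|f^k\|\le(C_0\|f\|_\infty)^{k-1}\|f\|$ for some $C_0\ge1$. The power series of $P$ and $Q$ start at order two and converge in the unit disc. Hence
\begin{equation}\label{tame}
\|P(f)\|+\|Q(f)\|\le C_1\|f\|_\infty\|f\|\qquad\text{if }\|f\|_\infty\le1/(2C_0).
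\end{equation}
Take $\sigma=\min(\frac14,\frac1{2C_0},\frac1{2C_1})$. By (B2) with $\theta=\frac12-\eps$, there is $C_2<\infty$ such that $\|a(u,\cdot)\|\le C_2u^{-\eps}$ for all $u>0$.

Let $w_0=0$ and $w_{n+1}=a-\cM a+\cM P(w_n)$. We have $|a|\le\sigma/2$, and $\cM$ has norm $1/2$ on $L^\infty$. On the disc $|z|\le1/4$ we have $|P(z)|\le|z|/3$ and $|P'(z)|\le1$. So $|w_n|\le\sigma$ for all $n$. By \eqref{w} and \eqref{fix}, $w_n\to w$ uniformly.

Put $N_n=\sup_uu^\eps\|w_n(u,\cdot)\|$. Since $\cM[u^{-\eps}]\le u^{-\eps}$, estimate \eqref{tame} gives $N_{n+1}\le2C_2+N_n/2$. By (B5), $\|w(u,\cdot)\|\le4C_2u^{-\eps}$. Also $\|w(u,\cdot)\|_\infty\le C\min(1,u^\delta)$ by \eqref{w}. Using \eqref{tame} once more,
\[
\|R\|\le C\int_0^\infty\min(1,u^\delta)\,u^{-\eps}\,\frac{du}u<\infty.\qedhere
\]
\end{proof}

\begin{lemma}\label{local}
Let $\beta,\delta,\eps$ be as above, and let $\lambda\in B^\beta_\loc(J)\cap C^{1/2+\delta}_\loc(J)$ be the driver of a slit.
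\begin{enumerate}
\item[(a)] The curve $\eta$ is regular on $J$ and belongs to $B^{\beta+1/2}_\loc(J)$.
\item[(b)] If $\beta\le\beta'\le\beta+\eps$ and $\arg\eta'\in B^{\beta'-1/2}_\loc(J)$, then $\lambda\in B^{\beta'}_\loc(J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $t_0\in J$. Choose $\lambda_0\in B^\beta\cap C^{1/2+\delta}$ agreeing with $\lambda$ near $t_0$ in $J$. If $t_0=t_+$, use a higher-order reflection, which preserves both classes. Let $\chi$ be smooth, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Put
\[
\mu(t)=\chi\big((t-t_0)/h\big)\,\big(\lambda_0(t)-\lambda_0(t_0)\big).
\]
Then $\|\mu\|_{1/2}\le Ch^\delta$. For small $h$, Proposition~\ref{main} applies to $\mu$ and its curve $\tilde\eta$. By Lemma~\ref{linear}, (B3) and (B1), $\tilde\eta$ is regular and lies in $B^{\beta+1/2}_\loc$.

Let $r=t_0-h$ and $J'=(r,t_0+h]\cap J$. The drivers $\mu$ and $\lambda$ have the same increments on $J'$. So $\eta=\Psi\circ\tilde\eta$ on $J'$, where $\Psi=G_r^{-1}\circ\tilde G_r$ is conformal on a neighbourhood of $\tilde\eta(J')$. This proves (a). Moreover,
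\[
\arg\eta'=-\tfrac{\sqrt\pi}2D^{1/2}\mu+\operatorname{Im}R+(\arg\Psi')\circ\tilde\eta\qquad\text{on }J'.
\]
The last two terms lie in $B^{\beta-1/2+\eps}_\loc(J')$. So (b) follows from Lemma~\ref{linear}.
\end{proof}

\subsection{Starting the bootstrap}

The next lemma is a crude local form of the theorem of Rohde and Wang. We prove it because we assume nothing about the earlier part of the curve.

\begin{lemma}\label{seed}
If $\eta(J)$ has a regular $C^{1,\alpha}_\loc$ parametrization with $0<\alpha\le\frac12$, then $\lambda\in C^{1/2+\alpha/8}_\loc(J)$.
\end{lemma}

\begin{proof}
All estimates are uniform for $t$ in a compact subset of $J$ and $0<u\le u_0$, with $u_0$ small. Let $r=t-u$ and $d=|\eta(t)-\eta(r)|$. Choose Euclidean coordinates in which $\eta(r)=0$ and the forward tangent there is the positive real direction. Then $|\arg\eta(t)|\le Cd^\alpha$. The part of $\partial\Omega_r$ in the disc $\Delta=\{|z|<\sqrt d\}$ is a single arc from $\partial\Delta$ to $0$, on which $|\arg(-z)|\le Cd^{\alpha/2}$.

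On $\Delta\cap\Omega_r$, consider the harmonic function
\[
\arg G_r(z)-\tfrac\pi2-\tfrac12\arg z,
\]
where $\arg z=0$ on the positive axis. It is bounded by an absolute constant. The map $G_r$ sends the left side of the arc to $\R_-$ and the right side to $\R_+$. So the boundary values on both sides are $O(d^{\alpha/2})$. By Beurling's estimate, $\partial\Delta$ has harmonic measure $O(d^{1/4})$ from $\eta(t)$. Therefore
\begin{equation}\label{angle}
|\arg Z(u,t)-\pi/2|\le Cd^{\alpha/2}.
\end{equation}

In particular $|X|\le Y$ for $u\le u_0$. Then \eqref{XY} gives $2u\le Y^2\le4u$, and \eqref{cr} gives $\partial_u\log\crad\ge1/(4u)$. Integrating from $u$ to $u_0$,
\[
d\le C\dist(\eta(t),\partial\Omega_r)\le C\crad(u,t)\le Cu^{1/4}.
\]
Now \eqref{angle} gives $|X|\le Cu^{1/2+\alpha/8}$. The first identity in \eqref{XY} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
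By (B1) and Lemma~\ref{local}(a), (i) implies (ii). Trivially (ii) implies (iii).

Assume (iii). By Lemma~\ref{comp}, the arclength parametrization $c$ of $\eta(J)$ is in $B^{s+1/2}_\loc$. So $\Theta=\arg c'$ is in $B^{s-1/2}_\loc$. By (B1) and Lemma~\ref{seed}, $\lambda\in C^{1/2+\delta}_\loc(J)$ for some $\delta\in(0,\frac12)$. Hence $\lambda\in B^\beta_\loc(J)$ for some $\beta\in(\frac12,s]$. Fix $0<\eps<\min(\delta,1-1/p)$.

We show that any such $\beta$ can be replaced by $\beta'=\min(s,\beta+\eps)$. By Lemma~\ref{local}(a), $\eta=c\circ\ell$, where $\ell'=|\eta'|$ is positive, continuous and in $B^{\beta-1/2}_\loc$. Either $\beta'-\frac12<1$, or $\beta-\frac12\ge1-\eps>1/p$. In both cases Lemma~\ref{comp} gives $\arg\eta'=\Theta\circ\ell\in B^{\beta'-1/2}_\loc(J)$. By Lemma~\ref{local}(b), $\lambda\in B^{\beta'}_\loc(J)$. Finitely many steps give (i).
\end{proof}

\section{The length of a quasiarc}

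In this section $\eta$ is a $K$-quasiarc, and all constants depend only on $K$. By the Ahlfors--Rickman characterization \cite{Ri}, there is a $K'$-quasiconformal homeomorphism $F$ of $\C$, with $K'=K'(K)$, that maps $(-\infty,0]$ onto $\eta(-\infty,T]$. Write $\eta(t)=F(x_t)$. For $r<t$ and $z\in\HH$, put
\begin{equation}\label{psi}
\psi_{r,t}(z)=G_r\big(F(x_r-(x_t-x_r)z^2)\big).
\end{equation}
This is a $K'$-quasiconformal self-map of $\HH$ fixing $0$ and $\infty$. We extend it to $\C$ by reflection. It maps $[0,i]$ onto $G_r(\eta[r,t])$, and $\psi_{r,t}(i)=Z(t-r,t)$.

Let $v(I)=d(I)/|I|$.

\begin{lemma}\label{qa}
\begin{enumerate}
\item[(a)] $|Z(u,t)|\asymp Y(u,t)\asymp\sqrt u$.
\item[(b)] $v(I)\asymp\exp E_{|I|}(t)$ for every $t\in I$.
\item[(c)] There is $\kappa>0$ such that $c\,|I'|/|I|\le d(I')/d(I)\le C(|I'|/|I|)^\kappa$ whenever $I'\subset I$.
\item[(d)] $E(t)-E_h(t)\asymp S_h(t)$ for $0<h\le\infty$.
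\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\psi=\psi_{t-u,t}$. Quasiconformal maps of $\C$ are quasisymmetric, and $\psi(\R)=\R$. Hence $\max_{[0,i]}|\psi|\le C|\psi(i)|\le C'\operatorname{Im}\psi(i)$. A slit of capacity $2u$ does not fit in a half-disc of radius less than $\sqrt{2u}$. So $\sqrt{2u}\le C|Z|\le C'Y\le2C'\sqrt u$.

(b) Let $I=[b-h,b]$. The quasiarc condition gives $d(I)/K\le\dist(\eta(b),\partial\Omega_{b-h})\le d(I)$. So $d(I)\asymp\crad(h,b)$. By (a) and \eqref{cr},
\begin{equation}\label{doubling}
\partial_h\log\crad(h,t)\asymp1/h.
\end{equation}
Let $t\in I$ and $r=t-h$, so that $h\le b-r\le2h$. By (a), the points $\eta(t)$ and $\eta(b)$ are at bounded hyperbolic distance in $\Omega_r$. Koebe's theorem and \eqref{doubling} give
\[
\crad(h,t)\asymp\crad(b-r,b)\asymp\crad(h,b)\asymp d(I).
\]
Now apply \eqref{cr} and (a).

(c) Take $t\in I'$. The lower bound follows from (b), because $E_h(t)$ decreases in $h$. The upper bound follows from \eqref{doubling} and the last display.

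(d) Fix $t$. Put $\xi(u)=\lambda(t)-\lambda(t-u)$ and $V=\xi-X$. By \eqref{XY}, $V'=2X/|Z|^2=XY'/Y$, and hence $(VY)'=\xi Y'$. With (a), these two identities give
\[
|V(u)|\le C\int_0^u|X(x)|\frac{dx}x,\qquad|V(u)|\le\frac C{\sqrt u}\int_0^u|\xi(x)|\frac{dx}{\sqrt x}\le C\int_0^u|\xi(x)|\frac{dx}x.
\]
By Hardy's inequality, the $L^2(0,h)$ norm of $V/u$ is at most a constant times that of $X/u$, and also at most a constant times that of $\xi/u$. Since $\xi=X+V$, the norms of $X/u$ and $\xi/u$ are comparable. By (a), this is (d).
\end{proof}

\begin{lemma}\label{kernel}
Suppose that, along a sequence of pairs $(h,t)$,
\begin{equation}\label{flat}
\frac{\eta(t)-\eta(t-xh)}{\eta(t)-\eta(t-h)}\longrightarrow x\qquad\text{locally uniformly in }x\ge0.
\end{equation}
Then $\crad(h,t)/|\eta(t)-\eta(t-h)|\to4$.
\end{lemma}

\begin{proof}
Apply the map $z\mapsto(\eta(t)-z)/(\eta(t)-\eta(t-h))$ to $\Omega_{t-h}$. For each $L>1$, the quasiarc condition shows that the part of the boundary with $x\ge L$ eventually lies outside the disc of radius $L/(2K)$ about $0$. So the image domains converge to $\C\setminus[1,\infty)$ in the sense of Carath\'eodory. This domain has conformal radius $4$ at $0$.
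\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The comparison of $E$ with $S$ is Lemma~\ref{qa}(d). For any continuous curve,
\[
\len\eta[a,b]=\lim_{h\to0}\int_{a+h}^b\frac{|\eta(t)-\eta(t-h)|}h\,dt,
\]
because the integral is an average of lengths of inscribed polygons of mesh $h$. By Lemma~\ref{qa}(b), the integrand is comparable to $e^{E_h(t)}$. Monotone convergence gives $\len\eta(I)\asymp\int_Ie^E$ for every $I$. This settles the case where the integral is infinite.

Otherwise $\eta$ is absolutely continuous on $I$. At a point $t$ of differentiability we have $|\eta'(t)|\asymp e^{E(t)}\ge1$. So $E(t)<\infty$ and $\eta'(t)\ne0$. Lemma~\ref{kernel} gives $\crad(h,t)/h\to4|\eta'(t)|$. By \eqref{XY} and Lemma~\ref{qa}(a),
\[
4h-Y(h,t)^2=\int_0^h\frac{4X^2}{|Z|^2}\,du\le Ch\,\big(E(t)-E_h(t)\big)=o(h).
\]
Now \eqref{cr} gives $|\eta'(t)|=e^{E(t)}$, and the formula follows.
\end{proof}

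\section{Proof of Theorem \ref{T3}}

Let $\tilde I$ be the union of $I$ and the adjacent interval of the same length on its left. Directly from the definitions,
\begin{equation}\label{carl}
\tfrac12[\lambda]_I^2\le\frac1{|I|}\int_IS_{|I|}(t)\,dt\le[\lambda]_{\tilde I}^2.
\end{equation}
The mean square oscillation of $\lambda$ on $I$ is at most $|I|\,[\lambda]_I^2$. So Campanato's criterion gives
\begin{equation}\label{camp}
\|\lambda\|_{1/2,I}\le C\sup_{I'\subset I}[\lambda]_{I'}.
\end{equation}
Since $\eta$ is continuous, injective and equal to the identity on $(-\infty,0]$, the conditions $|I|\to0$ and $\operatorname{ch}(I)\to0$ are equivalent. For the same reason, it suffices to check the quasiarc condition on short intervals. Dyadic subintervals of $I$ are taken to be closed.

\subsection{Three lemmas}

\begin{lemma}\label{JN}
If $[\lambda]_{I'}^2\le\eps$ whenever $|I'|\le2|I|$, then
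\[
\frac1{|I|}\int_IS_{|I|}(t)^k\,dt\le k!\,(C\eps)^k\qquad(k\ge1),
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
For dyadic $L\subset I$, put $b(L)=|L|^{-3}\iint_{\tilde L\times\tilde L}|\lambda(x)-\lambda(y)|^2\,dx\,dy$. Let $L_0\supset L_1\supset\cdots$ be the dyadic intervals containing $t$, and let $m_j$ be the mean of $\lambda$ on $\tilde L_j$. Then $|m_j-m_{j+1}|^2\le C|L_j|\,b(L_j)$, so
\[
|L_j|^{-1/2}|\lambda(t)-m_j|\le C\sum_{i\ge j}2^{(j-i)/2}\,b(L_i)^{1/2}.
\]
The range $|L_j|/2\le u\le|L_j|$ contributes at most $C|L_j|^{-1}|\lambda(t)-m_j|^2+Cb(L_j)$ to $S_{|I|}(t)$. By Young's convolution inequality, $S_{|I|}\le C\sum_Lb(L)1_L$ on $I$.

For $x\ne y$, the sum of $|L|^{-2}$ over dyadic $L$ with $x,y\in\tilde L$ is at most $C|x-y|^{-2}$. Hence $\sum_{L\subset L'}b(L)|L|\le C\eps|L'|$ for every dyadic $L'$. Finally,
\[
\int_I\Big(\sum_Lb(L)1_L\Big)^k\le k!\sum_{L^1\supset\dots\supset L^k}b(L^1)\cdots b(L^k)\,|L^k|\le k!\,(C\eps)^k|I|,
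\]
where we sum over the smallest interval first.
\end{proof}

\begin{lemma}\label{koebe}
For every $\eps\in(0,1)$ there is $N$ such that, for any slit, $\|\lambda\|_{1/2,[t-Nh,t]}\le N^{-2}$ implies
\[
\left|\frac{\eta(t)-\eta(t-xh)}{\eta(t)-\eta(t-h)}-x\right|\le\eps\qquad(0\le x\le1/\eps).
\]
For $\eps=1/2$ this gives $d(I)\le2\operatorname{ch}(I)$, where $I=[t-h,t]$.
\end{lemma}

\begin{proof}
The map $\varphi(\zeta)=G_{t-Nh}^{-1}(2i\sqrt{Nh}\,\zeta)$ is univalent on $\{\operatorname{Re}\zeta>0\}$. By \eqref{w}, $\eta(t-xh)=\varphi(\zeta_x)$, where
\[
\zeta_x=\sqrt{1-x/N}\,\big(1+O(N^{-2})\big)=1-\frac x{2N}+O_\eps(N^{-2}).
\]
Koebe's distortion theorem gives $\varphi(\zeta)-\varphi(1)=\varphi'(1)\big(\zeta-1+O(|\zeta-1|^2)\big)$ near $1$. Hence
\[
\eta(t)-\eta(t-xh)=\frac{\varphi'(1)}{2N}\big(x+O_\eps(1/N)\big).\qedhere
\]
\end{proof}

Call $\lambda$ \emph{little H\"older} if $\lambda(t)-\lambda(t-u)=o(\sqrt u)$ uniformly in $t$ as $u\to0$. In that case Lemma~\ref{koebe} shows that $\eta$ is a quasiarc, and that \eqref{flat} holds uniformly in $t$ as $h\to0$.

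\begin{lemma}\label{little}
If $\eta$ is asymptotically smooth, then $\lambda$ is little H\"older.
\end{lemma}

\begin{proof}
The curve $\eta$ is a quasiarc. By \eqref{XY} and Lemma~\ref{qa}(a), it suffices to show that $\arg Z(t_n-r_n,t_n)\to\pi/2$ whenever $0<t_n-r_n\to0$. In the notation of \eqref{psi}, put
\[
F_n(z)=\frac{F(x_{r_n}+(x_{t_n}-x_{r_n})z)-\eta(r_n)}{\eta(t_n)-\eta(r_n)},\qquad\psi_n=\frac{\psi_{r_n,t_n}}{|\psi_{r_n,t_n}(i)|}.
\]
These are normalized $K'$-quasiconformal maps of $\C$. Every subsequence has a further subsequence along which they converge to quasiconformal maps $F_\infty$ and $\psi_\infty$.

For fixed $x<0$, the arc $F_n[x,1]$ is similar to a subarc of $\eta$ whose chord tends to $0$. By asymptotic smoothness, $F_\infty[x,1]$ is a segment. Since $F_\infty$ fixes $0$ and $1$, it maps $(-\infty,0]$ onto itself.

The maps $F_n(-\psi_n^{-1}(z)^2)$ are conformal on $\HH$. Their limit maps $\HH$ conformally onto $\C\setminus(-\infty,0]$ and fixes $0$ and $\infty$. So it equals $-cz^2$ for some $c>0$. It sends $\psi_\infty(i)$ to $1$, and therefore $\arg\psi_\infty(i)=\pi/2$.
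\end{proof}

\subsection{Part (a)}

By Lemma~\ref{little} and \eqref{camp}, either condition in (a) implies that $\lambda$ is little H\"older. So we may assume this. Let $h=|I|\to0$. By \eqref{cr}, \eqref{w} and Lemmas \ref{kernel} and~\ref{koebe}, uniformly in $I$ and $t\in I$,
\[
e^{E_h(t)}=\frac{\crad(h,t)}{Y(h,t)^2}=(1+o(1))\frac{|\eta(t)-\eta(t-h)|}h=(1+o(1))\frac{\operatorname{ch}(I)}h.
\]
Theorem~\ref{T2} then gives
\[
\frac{\len\eta(I)}{\operatorname{ch}(I)}=(1+o(1))\,\frac1h\int_Ie^{E(t)-E_h(t)}\,dt,
\]
and $E-E_h\asymp S_h$ by Lemma~\ref{qa}(d). If the left side tends to $1$, the inequality $e^x\ge1+x$ and \eqref{carl} give $[\lambda]_I\to0$. Conversely, if $[\lambda]_I\to0$, expand the exponential and apply Lemma~\ref{JN}. The right side then tends to $1$. \qed

\subsection{Part (b)}

Suppose that $\sup_I[\lambda]_I<\infty$. By \eqref{carl}, Lemma~\ref{qa}(d) and Chebyshev's inequality, there is $M'$ such that for every $I$ the set
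\[
A=\{t\in I:E(t)-E_{|I|}(t)\le M'\}
\]
has measure at least $|I|/2$. For $t'<t$ in $A$, Lemma~\ref{qa}(b) gives
\[
|\eta(t)-\eta(t')|\asymp(t-t')\,e^{E_{t-t'}(t)}\asymp(t-t')\,v(I).
\]
MacManus \cite{Ma} proved that every $L$-bi-Lipschitz map from a subset of $\R$ into $\C$ extends to a $C(L)$-bi-Lipschitz homeomorphism of $\C$. Let $\Phi$ be such an extension of $\eta/v(I)$ from $A$. Then $\Sigma=v(I)\Phi(I)$ is chord-arc with a uniform constant. It contains $\eta(A)$, and $\mathcal H^1(\eta(A))\ge c\,d(I)$. So $\eta$ has big pieces of chord-arc curves.

Conversely, suppose that $\eta$ has big pieces with constant $M$. Constants now depend only on $K$ and $M$. Fix $I$ and the corresponding $\Sigma$, and let $A=\{t\in I:\eta(t)\in\Sigma\}$. This set is closed.

\emph{Step 1: if $I'\subset I$ and $t_0<\dots<t_k$ lie in $A\cap I'$, then}
\begin{equation}\label{pack}
\sum_{j=1}^k d([t_{j-1},t_j])\le KM\,d(I').
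\end{equation}
List the points $\eta(t_j)$ in the order in which $\Sigma$ visits them. The distances between consecutive points in this list sum to at most $Md(I')$. Suppose that $m$ of the numbers $d([t_{j-1},t_j])$ exceed $K\tau$. By the quasiarc condition, the points split into $m+1$ groups at mutual distance greater than $\tau$. So at least $m$ of the consecutive distances along $\Sigma$ exceed $\tau$. Integrating over $\tau>0$ gives \eqref{pack}.

\emph{Step 2: an $A_1$ weight.} Fix $n$. Call a dyadic subinterval of $I$ a \emph{leaf} if it has generation $n$ and meets $A$, or if it is maximal among those of generation at most $n$ that miss $A$. The leaves tile $I$. Let $W=v(L)$ on each leaf $L$. We claim that if $I'$ is dyadic and is a union of at least two leaves, then
\begin{equation}\label{A1}
\int_{I'}W=\sum_{L\subset I'}d(L)\le C\,d(I').
\end{equation}

Call the closures $U$ of the components of $I'\setminus A$ \emph{gaps}. All but at most two gaps have both endpoints in $A$. So $\sum_Ud(U)\le(KM+2)d(I')$ by \eqref{pack}.

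Cut each leaf that meets $A$ at its first and last points in $A$. By \eqref{pack}, the middle pieces contribute at most $KMd(I')$. Each end piece lies in a gap, and each gap contains at most two of them.

A leaf $L$ that misses $A$ lies in a gap $U$. Its parent meets $A$, so $L$ is within distance $|L|$ of an endpoint of $U$. Thus $U$ contains at most four such leaves of each length. By Lemma~\ref{qa}(c), together they contribute at most $Cd(U)$. This proves \eqref{A1}.

By Lemma~\ref{qa}(c), $W\ge c\,v(I')$ on such an interval $I'$. On every other dyadic interval, $W$ is constant. So $W$ is a dyadic $A_1$ weight, with constant independent of $n$. The reverse H\"older inequality \cite{CF} gives $\theta>0$ with $\int_IW^{1+\theta}\le Cv(I)^{1+\theta}|I|$. Hence
\[
\int_{\{W>\Lambda v(I)\}}W\le C\Lambda^{-\theta}d(I)\le\frac{d(I)}{2M^2}
\]
for a suitable constant $\Lambda$.

\emph{Step 3: a large set of good times.} Let $A_n$ be the union of the leaves that meet $A$. Since $\Sigma$ is $M$-chord-arc, $\mathcal H^1(\Sigma\cap\eta(L))\le Md(L)$. So $\int_{A_n}W\ge d(I)/M^2$. By Step~2, the set $A_n\cap\{W\le\Lambda v(I)\}$ has measure at least $c_1|I|$, where $c_1=1/(2M^2\Lambda)$.

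On this set, Lemma~\ref{qa}(b) gives $E_{2^{-n}|I|}-E_{|I|}\le M'$ for a constant $M'$. The subsets of $I$ defined by this last inequality decrease with $n$. Therefore
\begin{equation}\label{good}
\big|\{t\in I:E(t)-E_{|I|}(t)\le M'\}\big|\ge c_1|I|\qquad\text{for every }I.
\end{equation}

\emph{Step 4: the John--Nirenberg iteration.} Take a large constant $\Lambda'$, and consider the maximal dyadic $L\subset I$ with $v(L)>\Lambda'v(I)$. By Lemma~\ref{qa}(b), they miss the set in \eqref{good}. So their total length is at most $(1-c_1)|I|$. By maximality, $v(L)\le2\Lambda'v(I)$. Repeat the construction inside each $L$.

After $k$ rounds we find that, for $t$ outside a set of measure $(1-c_1)^k|I|$, every dyadic $L\ni t$ has $v(L)\le(2\Lambda')^kv(I)$. For such $t$, Lemma~\ref{qa}(b) gives $E(t)-E_{|I|}(t)\le Ck$. So $\int_I(E-E_{|I|})\le C|I|$. By Lemma~\ref{qa}(d) and \eqref{carl}, $[\lambda]_I\le C$. \qed

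\subsection{Part (c) and Corollary \ref{C4}}

If $\eta$ is chord-arc, apply (b) with $\Sigma=\eta(I)$. If $\sup_I[\lambda]_I$ is small enough, then $\eta$ is a $2$-quasiarc by \eqref{camp} and Lemma~\ref{koebe}. Theorem~\ref{T2} and Lemma~\ref{qa} give
\[
\len\eta(I)\le Cv(I)\int_Ie^{CS_{|I|}(t)}\,dt
\]
with $C$ absolute. By Lemma~\ref{JN}, the integral is at most $2|I|$ when the supremum is small enough. So $\eta$ is chord-arc. This proves (c). \qed

\begin{proof}[Proof of Corollary \ref{C4}]
Under the integral condition, $S$ is bounded and $[\lambda]_I^2\le2\int_0^{|I|}\omega(u)^2u^{-2}du\to0$. By Theorem~\ref{T3}(a), $\eta$ is asymptotically smooth, and hence a quasiarc. By Lemma~\ref{qa}(b) and (d), $\operatorname{ch}(I)\asymp|I|$. So $\eta$ is bi-Lipschitz.

For the example, take a large integer $N$ and put
\[
\lambda(t)=\sum_{k\ge1}k^{-1/2}N^{-k/2}\sin(N^kt),\qquad0\le t\le1.
\]
Then $\omega(u)=O(\sqrt u\,|\log u|^{-1/2})$. So $\lambda$ is little H\"older, it generates a slit \cite{MR,Li}, and $\eta$ is a quasiarc.

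Fix $t>0$ and a large $k$, and let $u$ range over $[N^{-k},10N^{-k}]$. The $k$th term of $\lambda(t)-\lambda(t-u)$ has root mean square at least $ck^{-1/2}N^{-k/2}$ over this range. The other terms sum to at most $Ck^{-1/2}N^{-(k+1)/2}$ in absolute value. Here $c$ and $C$ are absolute. For large $N$, this range therefore contributes at least $c'/k$ to $S(t)$. So $S(t)=\infty$ for every $t>0$. By Theorem~\ref{T2}, no subarc of the slit is rectifiable.
\end{proof}

\end{document}
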